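\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}

\title{The Eden model and the memory of its seed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eden model grows a connected subset of a graph from a single seed by repeatedly adjoining the outer endpoint of a uniformly chosen boundary edge. On the complete binary tree this is the binary search tree process, whose tail $\sigma$-field is known. We consider the lattice $\bZ^d$. For $d\ge20$ we prove that the seed can be recovered from the cluster of $k$ sites with mean square error $k^{o(1)}$. Nothing is assumed about the curvature of the limit shape or the size of the fluctuations. If the variance of passage times grows at least like some power of the distance, then the error is bounded, the estimate converges almost surely, and the tail $\sigma$-field is non-trivial. The main step, valid for all $d\ge2$, shows that large fluctuations force the limit shape to be smooth, with an exponent that does not depend on the dimension.
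\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A randomly growing set typically ends up filling the graph on which it lives, and the interesting question is which of its early accidents remain visible forever. Evans, Gr\"ubel and Wakolbinger \cite{EGW} answered this question for trickle-down processes by computing their Doob--Martin boundaries and tail $\sigma$-fields. Their leading example is the binary search tree process, which adds a uniformly chosen external vertex to the current subtree of the complete binary tree. Its tail $\sigma$-field is generated by a random probability measure that records the limiting proportions of the subtrees.

The same rule makes sense on any locally finite graph: choose uniformly an edge that leaves the current set, and adjoin its outer endpoint. On $\bZ^d$ this is the \emph{Eden model} \cite{Eden}. The structure that makes the tree tractable is now absent. Different branches compete for the same sites, and the hitting probabilities do not factorize. Moreover, the rescaled cluster has a deterministic limit, so any persisting randomness must be sought at a finer scale. The most basic thing that the cluster might remember is where it started.

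A cluster of $k$ sites has radius of order $k^{1/d}$. The estimates of Kesten \cite{Kesten} and Alexander \cite{Alexander} locate its seed to within $k^{1/(2d)+o(1)}$. We show in Theorem~\ref{T:seed} that for $d\ge20$ the error can be made smaller than every power of $k$, however rough the boundary of the cluster may be. Theorem~\ref{T:tail} gives a bounded error and a non-trivial tail $\sigma$-field. That second theorem is conditional: it assumes a polynomial lower bound on the variance of passage times, which we do not prove.

The reason to expect such results is the following heuristic. Suppose that at distance $r$ from the seed, passage times fluctuate by $r^\chi$ and geodesics wander by $r^\xi$. Then about $r^{(1-\xi)(d-1)}$ directions behave independently, and averaging over directions leaves a variance of $r^{2\chi-(1-\xi)(d-1)}$ from that scale. The conjectured exponents make these variances summable over dyadic $r$ exactly when $d\ge3$. The number $20$ is thus presumably an artifact of our proof.

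The difficulty is to show that there are many independent directions. This is usually derived from a curvature assumption on the limit shape, as in \cite{Newman}. If the shape were a polytope, all long geodesics could leave the seed along finitely many tubes. We avoid the assumption by playing the two exponents against each other. Theorem~\ref{T:smooth} says that, where passage times fluctuate by a polynomially large amount $\lambda$, a geodesic determines the normal vector of the limit shape to within about $\lambda^{-1/9}$. Fluctuations of size $\lambda$ are therefore averaged over about $\lambda^{(d-1)/9}$ directions, which is enough when $d-1>18$.

The paper is organized as follows. In Section~\ref{S:eden} we construct the model and state the results. Section~\ref{S:convex} contains the consequences of convexity that we need, and Section~\ref{S:conc} uses them to bound all passage times near a given direction in terms of a single function. We show in Section~\ref{S:ties} that a geodesic seldom has a disjoint competitor that is almost as fast. In Section~\ref{S:shear} we deduce that the effects of many small shears of the lattice add up, and this gives the smoothness theorem. We average over directions in Section~\ref{S:average} and return to the seed and the tail $\sigma$-field in Section~\ref{S:tail}.

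Recovery of the source of a growth process has been studied mostly on trees; see \cite{SZ,KL,BDL}. Differentiability and strict convexity of the planar Eden shape were proved recently in \cite{OpenAI}, and the differentiability argument was adapted to planar last-passage percolation in \cite{JRS}. We do not use these results. For recent fluctuation bounds in rotationally invariant models, where curvature is automatic, see \cite{BSS,AB}.

Finally, several of our tools have precedents. Bakhtin and Dow \cite{BD} use shears to prove differentiability of shape functions in continuous space, where infinitesimal shears are available. Lemma~\ref{L:extrap} is a version for exponential variables of Gaussian inequalities in the line of \cite{Ehrhard,PV,Chen}, proved by the stochastic method of \cite{Borell,Lehec}. The rearrangement of pieces of a long geodesic in Proposition~\ref{P:conc} follows ideas in \cite{Burago,Alexander}. Slowing down a region by applying the Harris inequality on a grid appears in \cite{GH}.

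\section{The Eden construction}\label{S:eden}

\subsection{Clusters and passage times}

Let $d\ge2$ and write $|x|$ for the supremum norm. Give the edges $f$ of $\bZ^d$ independent exponential weights $\tau(f)$ with mean $1$. For a path $\pi$, let $\tau(\pi)$ be its total weight, $|\pi|$ its number of edges, and $\Delta\pi$ its displacement. The \emph{passage time} $T(x,y)$ is the least weight of a path from $x$ to $y$, and the almost surely unique minimizer is the \emph{geodesic}. Passage times between sets are defined in the same way.

Let $X_k$ consist of the $k$ sites closest to a given \emph{seed} in the metric $T$. By the lack of memory of the exponential distribution, $(X_k)_{k\in\bN}$ is the Markov chain described in the Introduction. We write $\bP^x$ and $\bE^x$ when the seed is $x$. The balls $\{y:T(x,y)\le t\}$, $t\ge0$, form the continuous time version of the chain, in which each occupied site infects each neighbor at rate $1$.

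Put $\bar T(x):=\bE T(0,x)$. There is a norm $\mu$, invariant under the symmetries of the lattice, such that $T(0,x)/\mu(x)\to1$ almost surely as $|x|\to\infty$; see \cite{ADH}. Its unit ball is the \emph{limit shape}. By \cite{Alexander},
\begin{equation}\label{E:alex}
\mu(x)\le\bar T(x)\le\mu(x)+C|x|^{1/2}\log(2+|x|).
\end{equation}
The letters $c$ and $C$ denote positive constants that depend only on $d$, unless we say otherwise.

Call $p\in\bR^d$ a \emph{normal} if $\max\{p\cdot x:\mu(x)\le1\}=1$. It is a \emph{normal at $x$} if, in addition, $p\cdot x=\mu(x)$. For a normal $p$, define the \emph{gap} and the \emph{excess} by
\[
g(x):=\mu(x)-p\cdot x,\qquad E(\pi):=\tau(\pi)-p\cdot\Delta\pi,\qquad E(x,y):=T(x,y)-p\cdot(y-x).
\]
The gap is non-negative, convex and positively homogeneous. The excess is additive along paths.

Let $\cP$ be the set of normals with $\sum_{j\ge2}|p_j|\le p_1/2$. Symmetry and convexity give $\mu(x)\ge\mu(e_1)|x|$, and $p_1\le\mu(e_1)$. Hence
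\begin{equation}\label{E:cone}
g(x)\ge\mu(e_1)\bigl(|x|/2-(x_1)_+\bigr),\qquad p\in\cP.
\end{equation}

\subsection{Statement of the results}

\begin{theorem}\label{T:seed}
Let $d\ge20$. There is a map $\Phi$ from the finite connected subsets of $\bZ^d$ to $\bR^d$ such that, for every $\varepsilon>0$,
\[
\sup_{x\in\bZ^d}\bE^x|\Phi(X_k)-x|^2=O(k^\varepsilon)\qquad\text{as }k\to\infty.
\]
\end{theorem}

The next hypothesis says that the fluctuation exponent is not zero. It is used only where it is named.

\begin{hypothesis}\label{H:poly}
There is $\eta>0$ such that $\Var T(0,x)\ge|x|^{3\eta}$ for all sufficiently large $|x|$.
\end{hypothesis}

\begin{theorem}\label{T:tail}
Let $d\ge20$ and suppose that Hypothesis~\ref{H:poly} holds. There is an $\bR^d$-valued harmonic function $H$ for the Eden chain such that $H(A+x)=H(A)+x$, $H(\{0\})=0$, and
\[
\sup_k\bE^x|H(X_k)-x|^2<\infty.
\]
The martingale $H(X_k)$ converges almost surely to a non-degenerate limit. In particular, the tail $\sigma$-field and the Poisson boundary of the chain are non-trivial.
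\end{theorem}

Both theorems come from a bound for passage times averaged over directions. Choose $v$ uniformly from $\{v\in\bR^d:v_1=0,\ \sum_j|v_j|\le1/4\}$, and let $m$ be the distribution of the normal that is a positive multiple of $e_1+v$. Put
\[
Y_N:=\int T\bigl(0,\{x:p\cdot x\ge N\}\bigr)\,m(dp).
\]

\begin{theorem}\label{T:var}
Let $d\ge20$. Then $\Var Y_N=O(N^\varepsilon)$ for every $\varepsilon>0$. Under Hypothesis~\ref{H:poly}, $\Var Y_N=O(1)$.
\end{theorem}

\section{Convexity background}\label{S:convex}

We use the Harris, van den Berg--Kesten (BK) and Efron--Stein inequalities in their standard forms; see \cite{ADH}. A union bound over paths gives $c_0>0$ such that, for every $k$,
\begin{equation}\label{E:length}
\bP\{\text{some self-avoiding $\pi$ from $0$ has $|\pi|\ge k$ and $\tau(\pi)\le2c_0|\pi|$}\}\le e^{-k}.
\end{equation}

A \emph{path minimum} is a function of finitely many weights that is the minimum of finitely many terms, each a constant plus a sum of distinct weights. It is concave and increasing. The statements of this section extend to $T(0,x)$ and $E(0,x)$, by restricting paths to larger and larger boxes.

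The weights have a log-concave joint density. By Pr\'ekopa's theorem \cite{Prekopa}, if $F$ is a path minimum and $A$ is a convex event, then
\begin{equation}\label{E:logconcave}
s\mapsto\bP(A\cap\{F\ge s\})\quad\text{is log-concave}.
\end{equation}
Jensen's inequality for the convex function $s\mapsto-\log\bP\{F\ge s\}$ then gives
\begin{equation}\label{E:mean}
\bP\{F\ge\bE F\}\ge1/e.
\end{equation}

The next lemma says that the lower tail of a path minimum cannot end abruptly.

\begin{lemma}\label{L:extrap}
Let $F$ be a path minimum, $b\ge1$ and $v\ge0$. Suppose that $\bP\{F\ge s+v\}\ge e^{-b}$ and $\bP\{F\le s\}\ge e^{-b}$. Then
\begin{itemize}
\item[(i)] $\bP\{F\le s-\kappa v+16\kappa^2b\}\ge\exp(-20\kappa^2b)$ for every $\kappa\ge1$;
\item[(ii)] $\bP\{F\le s-v/(10b)+b\}\ge e^{-5}\,\bP\{F\le s\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write each weight as half the sum of the squares of two coordinates of a standard Gaussian vector $\xi$. Then $F(\xi)-\|\xi\|^2/2$ is concave, where $\|\cdot\|$ is the Euclidean norm. Thus, if $\kappa>0$ and $\xi_2=\xi_1+\kappa(\xi_1-\xi_0)$,
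\begin{equation}\label{E:semi}
F(\xi_2)\le F(\xi_1)-\kappa\bigl(F(\xi_0)-F(\xi_1)\bigr)+\tfrac12\kappa(1+\kappa)\|\xi_1-\xi_0\|^2.
\end{equation}

Let $B$ be a Brownian motion. The \emph{energy} of an adapted drift $u$ is $\frac12\bE\int_0^1\|u_t\|^2dt$. We use two facts due to F\"ollmer; see \cite{Lehec}. First, the relative entropy of $B_1+\int_0^1u_t\,dt$ with respect to $B_1$ is at most the energy of $u$. Second, a set of Gaussian measure $e^{-\alpha}$ is reached at time $1$ almost surely by a drift of energy $\alpha$. That drift is a smooth function of time and position before time $1$, so it can be realized on the given Brownian motion.

Let $u^0$ and $u^1$ be such drifts for $\{F\ge s+v\}$ and $\{F\le s\}$, with endpoints $\xi_0$ and $\xi_1$. Write $\bP\{F\le s\}=e^{-\alpha}$. The drift $u^1+\kappa(u^1-u^0)$ leads to $\xi_2$ and has energy at most $(\sqrt\alpha+2\kappa\sqrt b)^2$. By Markov's inequality, $\frac12\|\xi_1-\xi_0\|^2\le4b/\delta$ with probability at least $1-\delta$.

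For any probability measure $\nu$ and event $A$, the quantity $\nu(A)\log(1/\bP(A))$ exceeds the relative entropy of $\nu$ by at most $\log2$. So \eqref{E:semi} yields
\[
\bP\Bigl\{F\le s-\kappa v+\frac{4\kappa(1+\kappa)b}{\delta}\Bigr\}\ge\exp\Bigl(-\frac{(\sqrt\alpha+2\kappa\sqrt b)^2+\log2}{1-\delta}\Bigr).
\]
Recall that $\alpha\le b$. Take $\delta=1/2$ for (i), and $\kappa=1/(10b)$, $\delta=1/(2b)$ for (ii).
\end{proof}

\section{Concentration near a given direction}\label{S:conc}

Throughout Sections~\ref{S:conc}--\ref{S:shear}, $n$ is large, $h:=(\log n)^2$, and $p$ is a normal. All bounds are uniform in $p$.

\begin{definition}
Let $z(\ell)=z_{p,n}(\ell)$ be the least number $z\ge h$ such that $\bP\{E(0,x)<-z\}\le e^{-h}$ for all $x\in\bZ^d$ with $|x|\le\ell$.
\end{definition}

The function $z$ is non-decreasing, and $z(1)=h$.

\begin{lemma}\label{L:BK}
If $1\le\ell\le n^3$, $k\ge1$ and $|x|\le k\ell$, then
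\[
\bP\{E(0,x)\le-Ckz(\ell)\}\le e^{-kh}.
\]
\end{lemma}

\begin{proof}
Since $E(0,x)\ge-C|x|$, we may assume that $\ell\ge h$. By \eqref{E:length}, outside an event of probability $e^{-kh}/2$, a geodesic from $0$ to $x$ with negative excess has at most $C_1k\ell$ edges.

Cut this geodesic into pieces, ending a piece when it has $\lfloor\ell\rfloor$ edges or when its excess falls below $-z(\ell)$. Every piece has excess at least $-2z(\ell)$, and at most $2C_1k$ pieces end for the first reason. Given $C_2$, a total excess below $-Ckz(\ell)$ with $C$ large therefore forces at least $j:=\lceil C_2k\rceil$ pieces to end for the second reason.

Sum over the displacements and types of the pieces up to the $j$-th of these. The BK inequality bounds the probability by a constant times $(Cn^{3d})^{j+2C_1k}e^{-hj}$. This is at most $e^{-kh}/2$ if $C_2$ is large.
\end{proof}

For $x\ne0$, let $q^-(x)$ and $q^+(x)$ be the lower and upper $e^{-3h}$-quantiles of $T(0,x)$. Let $\cG_n$ be the event that the following hold in $[-n^{10},n^{10}]^d$:
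\begin{itemize}
\item every weight is at most $3h$;
\item every self-avoiding path $\pi$ that starts there and has $|\pi|\ge3h$ satisfies $\tau(\pi)\ge2c_0|\pi|$;
\item $q^-(v-u)\le T(u,v)\le q^+(v-u)$ for all distinct sites $u,v$.
\end{itemize}
This event does not depend on $p$, and $\bP(\cG_n)\ge1-e^{-2h}$.

\begin{proposition}\label{P:conc}
For $k,\ell\ge1$ with $k\ell\le n^3$,
\begin{equation}\label{E:growth}
z(k\ell)\le C\sqrt k\,z(\ell),\qquad\text{and in particular}\qquad z(\ell)\le Ch\sqrt\ell.
\end{equation}
For $0<|x|\le n^2$,
\begin{equation}\label{E:conc}
\tfrac12g(x)-Cz(|x|)\le q^-(x)-p\cdot x\le q^+(x)-p\cdot x\le Ch\bigl(g(x)+z(|x|)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $\bar E(x):=\bE E(0,x)$. This function is subadditive, and $\bar E\ge g\ge0$.

Suppose that $Z:=z(k\ell)>h$. Then some $x$ with $|x|\le k\ell$ has $\bP\{E(0,x)\le-Z\}\ge e^{-h}$. By \eqref{E:mean} and Lemma~\ref{L:extrap}(i) with $\kappa=\sqrt k$,
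\[
\bP\{E(0,x)\le-\sqrt k\,Z+16kh\}\ge e^{-20kh}.
\]
Lemma~\ref{L:BK}, with $21k$ in place of $k$, gives $\sqrt k\,Z\le Ckz(\ell)$. This is \eqref{E:growth}.

The same argument, with $s=q^-(x)-p\cdot x$, $v=\bar E(x)-s$, $b=3h$ and $\kappa=1$, gives
\begin{equation}\label{E:lower}
q^-(x)-p\cdot x\ge\tfrac12\bar E(x)-Cz(|x|),\qquad|x|\le n^3.
\end{equation}
The lower bound in \eqref{E:conc} follows.

We next show that
\begin{equation}\label{E:meanupper}
\bar E(x)\le2g(x)+Cz(|x|),\qquad|x|\le n^2.
\end{equation}
Let $M=n^5$. By \eqref{E:alex} and Markov's inequality, $T(0,Mx)\le M(\mu(x)+2)$ with probability at least $cn^{-2}$. Fix a configuration in $\cG_n$ with this property. Its geodesic has at most $CM|x|$ edges.

Regard the geodesic as a continuous curve carrying $2d+1$ non-atomic measures: the weight, and the length traveled in each of the $2d$ lattice directions. The theorem of Stromquist and Woodall \cite{SW} says that, given $r$ finite non-atomic measures on an interval and a fraction in $[0,1]$, some union of at most $r$ intervals has exactly that fraction of each measure. Use the fraction $1/M$ and discard incomplete edges. We obtain at most $2d+1$ subpaths $\pi_i$ with
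\[
\sum_i|\pi_i|\le C|x|,\qquad\Bigl|\sum_i\Delta\pi_i-x\Bigr|\le C,\qquad\sum_iE(\pi_i)\le g(x)+C.
\]
By \eqref{E:lower}, $\bar E(\Delta\pi_i)\le2E(\pi_i)+Cz(|x|)$. Subadditivity gives \eqref{E:meanupper}.

Finally, \eqref{E:lower}, \eqref{E:meanupper} and Markov's inequality show that $\bP\{E(0,x)\ge s\}$ falls from $3/4$ to $1/4$ within the range $|s|\le C(g(x)+z(|x|))$. Log-concavity gives the upper bound in \eqref{E:conc}.
\end{proof}

\begin{lemma}\label{L:paths}
On $\cG_n$, the following hold for every self-avoiding path $\pi$ in $[-n^9,n^9]^d$ with $|\pi|\le n^2$.
\begin{itemize}
\item[(i)] If $\pi_1,\dots,\pi_k$ are edge-disjoint subpaths and $1\le\ell\le n$, then
\[
\sum_iE(\pi_i)\le E(\pi)+Cz(\ell)\Bigl(k+1+\sqrt{(k+1)|\pi|/\ell}\Bigr).
\]
\item[(ii)] If $p\in\cP$, $|\pi|\ge h^3$ and $(\Delta\pi)_1\le c|\pi|$, then $E(\pi)\ge c|\pi|$.
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition~\ref{P:conc}, a subpath with $j$ edges has excess at least $-Cz(\ell)(1+\sqrt{j/\ell})$. For (i), apply this to the $k+1$ complementary subpaths and use the Cauchy--Schwarz inequality.

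For (ii), note that $E(\pi)\ge2c_0|\pi|-C|\Delta\pi|$, which suffices when $|\Delta\pi|/|\pi|$ is small. Otherwise \eqref{E:cone} gives $g(\Delta\pi)\ge c|\pi|$, and $E(\pi)\ge g(\Delta\pi)/2-Ch\sqrt{|\pi|}$.
\end{proof}

\section{Slow regions and near ties}\label{S:ties}

Fix $\eta>0$ and $0<a<\eta/100$, and suppose that
\[
\lambda:=z(n)\ge n^\eta.
\]
From now on $L$ denotes a power of $\log n$. Its exponent depends only on $d$, $\eta$ and $a$, and may change from one occurrence to the next.

\subsection{Choice of a scale}

Let $\ell$ be the least positive integer with $z(\ell)\ge\lambda^{1/3}\ell^a$, and put $y:=z(\ell)$. Then $\ell\le n$. Minimality and \eqref{E:growth} give
\begin{equation}\label{E:scale}
\lambda^{1/3}\le y\le Cn^a\lambda^{1/3},\qquad n/\ell\ge c(\lambda/y)^2,\qquad\ell\ge c(y/h)^2,
\end{equation}
and
\begin{equation}\label{E:regular}
z(\alpha\ell)\le\alpha^ay,\qquad1/\ell\le\alpha\le1.
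\end{equation}

Consider the convex body $Q:=\{x\in\bR^d:|x|\le\ell,\ g(x)\le y\}$. Let $1/L\le\alpha\le1/2$ and $M\ge1$. Any translate of $M(Q-Q)$ is covered by $(CM/\alpha)^d$ translates of $\alpha Q$. Hence there are at most that many lattice points $o$, which we call \emph{anchors}, such that each site $u$ of the set is within distance $1$ of some $o+\alpha Q$. Assign one such anchor to $u$. For the sets we use, which lie in $[-n^9,n^9]^d$, \eqref{E:conc} and \eqref{E:regular} give
\begin{equation}\label{E:anchor}
E(o,u)\le Ch\alpha^ay\qquad\text{on }\cG_n.
\end{equation}

\subsection{Slowing down a region}

The definition of $y$ concerns events of probability $e^{-h}$. We first show that fluctuations of almost this size are much more common.

\begin{lemma}\label{L:slow}
There are $y_1\ge y/L$ and $r\in[c\ell,C\ell]$ such that
\[
\bP\bigl\{T(0,\{x:p\cdot x\ge r\})\ge r+y_1\bigr\}\ge1/L.
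\]
\end{lemma}

\begin{proof}
For some $x$ with $|x|\le\ell$, the event $\cG_n\cap\{E(0,x)\le-y\}$ has probability at least $e^{-h}/2$. On this event the geodesic has at most $C\ell$ edges. Each of its sites $u$ satisfies $E(0,u)=E(0,x)-E(u,x)\le Cy$, and so lies in $CQ$.

Let $K:=h^{2/a}$ and cut the geodesic into at most $C_1K$ pieces with at most $\ell/K$ edges each. Call a path \emph{fast} if it starts in $CQ$, has at most $\ell/K$ edges, and has excess at most $-y/(2C_1K)$. The pieces that are not fast have total excess at least $-y/2$, and every piece has excess at least $-CK^{-a}y$. So at least $cK^a=ch^2$ pieces are fast. By the BK inequality, a fast path exists with probability at least $1/2$.

Choose $\alpha=1/L$ so small that the bound in \eqref{E:anchor} is at most $y_0:=y/(4C_1K)$. Some anchor is assigned to the start of a fast path with probability at least $c\alpha^d$. By translation invariance,
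\begin{equation}\label{E:gain}
\bP\{E(0,v)\le-y_0\text{ for some }|v|\le2\ell\}\ge1/L.
\end{equation}

Put $M_t:=\max\{p\cdot v:T(0,v)\le t\}$. Let $\vartheta$ be the first time that $M_t\ge t+y_0$, truncated at $t_0:=C\ell$. For large $C$, \eqref{E:gain} says that $M_\vartheta-\vartheta\ge y_0$ with probability at least $1/L$.

We claim that $\bE M_\vartheta\le\bE\vartheta$. Construct the continuous time chain from Poisson infection clocks. At time $\vartheta$, start a new copy of it from a maximizing site, using the same clocks, and repeat. All the copies stay inside the original process. The claim follows from the law of large numbers, because $M_t\le(1+o(1))t$ by the shape theorem.

The variable $M_\vartheta-\vartheta$ can be negative only if $\vartheta=t_0$. Hence $\bE(t_0-M_{t_0})_+\ge y/L$. On the other hand, $t_0-M_{t_0}\le t_0$ always, and $t_0-M_{t_0}\le Chy$ on $\cG_n$, by \eqref{E:conc} applied to a site with bounded gap. Thus $t_0-M_{t_0}>y_1$ with probability at least $1/L$ for some $y_1\in[y/L,y]$. Take $r=t_0-y_1$.
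\end{proof}

Fix $J:=\lceil(hy/y_1)^{20}\rceil$, so that $J\le L$, and put $V:=J(Q-Q)$. Take a maximal set of points of $\bR^d$ whose differences lie outside $V$. The translates of $2V$ centered at these points are the \emph{cells}. Every translate of $JQ$ lies in a cell, and every translate of $2V$ meets at most $C$ cells. We only consider cells within distance $n^2$ of the origin.

\begin{lemma}\label{L:cell}
For a cell $R$, let $\cD_R$ be the event that every path $\pi$ in $R$ with $p\cdot\Delta\pi\ge c_0J\ell$ has $E(\pi)\ge J^{9/10}y$. Then $\bP(\cD_R)\ge e^{-L}$.
\end{lemma}

\begin{proof}
Choose anchors for $R$ with $\alpha=1/L$ so small that \eqref{E:anchor} gives $E(o,u)\le y_1/4$, and that $|p\cdot(u-o)|\le r/2$. There are at most $L$ anchors.

For an anchor $o$, consider the event that every path which starts at a site assigned to $o$, and ends on first entering $\{x:p\cdot(x-o)\ge r\}$, has excess at least $y_1/2$. This event is increasing. It has probability at least $1/L$, by Lemma~\ref{L:slow} and the triangle inequality. The event that $E(u,v)\ge-C\sqrt J\,y$ for all $u,v\in R$ is also increasing, and it contains $\cG_n$. By the Harris inequality, all these events hold together with probability at least $e^{-L}$.

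When they do, a path as in the statement splits into at least $cJ$ paths of the kind just considered and one remainder. Its excess is at least $cJy_1-C\sqrt J\,y\ge J^{9/10}y$.
\end{proof}

\subsection{Near ties}

Call a path $\pi$ \emph{regular} if $|\pi|=J\ell$, $p\cdot\Delta\pi\ge c_0J\ell$, and every initial segment $\pi'$ has $g(\Delta\pi')\le J^{3/4}y$. A regular path lies in a cell.

Cut any self-avoiding path into \emph{pieces}, ending a piece when it has $J\ell$ edges or when the gap of its displacement exceeds $J^{3/4}y$. Each piece meets at most $C$ cells. On $\cG_n$, every irregular piece other than the last has excess at least $J^{3/4}y/4$. Lemma~\ref{L:paths}(i) therefore bounds the number of irregular pieces of $\pi$ by
\begin{equation}\label{E:irregular}
C\Bigl(1+\frac{E(\pi)_+}{J^{3/4}y}+\frac{|\pi|}{J^{3/2}\ell}\Bigr).
\end{equation}

Let $x$ be a site with $|x|\le n$ and $g(x)\le L\lambda$. Write $T:=T(0,x)$ and let $\gamma$ be the geodesic. For $w\ge1$, say that a cell $R$ is \emph{$w$-tied} if some self-avoiding path from $0$ to $x$ has weight less than $T+w$, contains a regular subpath in $R$, and shares no edge of $R$ with $\gamma$.

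\begin{proposition}\label{P:ties}
For $1\le w\le\sqrt y$, the expected number of $w$-tied cells is at most $L\,(w/y)(n/\ell)$.
\end{proposition}

\begin{proof}
Fix a cell $R$ and let $\cO$ be generated by the weights outside $R$. Let $F$ be the infimum of the weights of self-avoiding paths from $0$ to $x$ that contain a regular subpath in $R$. We may assume that such paths exist. Given $\cO$, the function $F$ is a path minimum. Put $S(s):=\bP\{F\ge s\mid\cO\}$.

\emph{Step 1: the upper tail of $F$.} The event $\cD_R$ is increasing and depends only on the weights in $R$. By the Harris inequality and Strassen's theorem, we can increase those weights to obtain a configuration $\tau'$ with law $\bP(\cdot\mid\cD_R)$.

A regular subpath in $R$ has excess at least $J^{9/10}y$ in $\tau'$. If the original configuration is in $\cG_n$, then its endpoints can be joined there with excess at most $ChJ^{3/4}y$. The other edges of the path are no heavier in $\tau$ than in $\tau'$. Thus $F(\tau')\ge T+2y$ on $\cG_n$, and
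\[
S(s+2y)\ge e^{-L}\psi(s),\qquad\text{where }\psi(s):=\bP(\cG_n\cap\{T\ge s\}\mid\cO).
\]
The event $\cG_n\cap\{\psi(T)<e^{-h}\}$ has probability at most $e^{-h}$. So, for a suitable $b$ with $h\le b\le L$,
\begin{equation}\label{E:spread}
S(T+2y)\ge e^{-b}
\end{equation}
outside an event of probability $2e^{-h}$.

\emph{Step 2: the lower tail of $F$.} Put $t:=y/(20b)$, which exceeds $b$ and $w$. Suppose that \eqref{E:spread} holds. Apply Lemma~\ref{L:extrap}(ii) to the conditional law of $F$, with $v=y$ and with $s$ the realized value of $T+t$. This gives
\[
1-S(T+t)\le e^5(1-S(T))+e^{-b}.
\]
Let $T^R\ge T$ be the passage time from $0$ to $x$ without the edges of $R$. It is $\cO$-measurable, and $F<T^R$ forces $\gamma$ to meet $R$. Hence $1-S(T)\le1-S(T^R)\le\bP\{\gamma\text{ meets }R\mid\cO\}$. Since $S(T+t)\ge e^{-b}$, we conclude that
\begin{equation}\label{E:logS}
-\log S(T+t)\le Cb\bigl(\bP\{\gamma\text{ meets }R\mid\cO\}+e^{-h}\bigr).
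\end{equation}

\emph{Step 3: conditioning on the geodesic.} Condition on $\cO$, on $\gamma$, and on the weights along $\gamma$. This fixes $T$. The remaining weights in $R$ are independent exponentials conditioned on the event $A$ that no path from $0$ to $x$ is lighter than $\gamma$. This event is convex and increasing.

Define $F'$ like $F$, but allowing only paths that share no edge of $R$ with $\gamma$. Then $F'\ge F$, and $F'$ does not depend on the weights of $\gamma$ in $R$. Also $F'\ge T$ on $A$. By \eqref{E:logconcave} and then the Harris inequality,
\[
\bP\{F'\ge T+w\mid A\}\ge\bP\{F'\ge T+t\mid A\}^{w/t}\ge S(T+t)^{w/t}.
\]
Together with \eqref{E:logS}, this gives
\[
\bP\{R\text{ is $w$-tied}\}\le L\,(w/y)\,\bP\{\gamma\text{ meets }R\}+Le^{-h}.
\]

On $\cG_n$ we have $|\gamma|\le Cn$ and $E(\gamma)\le L\lambda$. By \eqref{E:irregular} and \eqref{E:scale}, $\gamma$ then meets at most $Ln/\ell$ cells. It remains to sum over the polynomially many cells.
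\end{proof}

\section{Shears and smoothness of the limit shape}\label{S:shear}

\begin{theorem}\label{T:smooth}
Let $d\ge2$, $\eta>0$ and $0<\beta<1/9$. The following holds for all sufficiently large $n$. Suppose that $p\in\cP$ and $\lambda:=z_{p,n}(n)\ge n^\eta$. If $x\in\bZ^d$ satisfies $|x|=n/2$ and $g(x)\le\lambda(\log n)^3$, then every normal $p'$ at $x$ satisfies
\[
|p'-p|\le\lambda^{-\beta}.
\]
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{S:ties}, with $a$ so small that $2a<\eta(1/9-\beta)$. Put
\[
k:=\lfloor\lambda^{1/9}\rfloor,\qquad G:=k^2\ell.
\]
The \emph{level} of a site is its first coordinate. By \eqref{E:cone}, $x_1\ge cn$. Fix $e\in\{\pm e_2,\dots,\pm e_d\}$.

\emph{Step 1: a single shear.} For $0\le i<x_1$, \emph{layer $i$} is the set of edges between levels $i$ and $i+1$. Obtain $\tau^i$ from $\tau$ by translating by $e$ the weights of all edges with both endpoints at levels greater than $i$. Then $\tau^i$ has the same law as $\tau$. Let $\gamma$ be the geodesic from $0$ to $x$ in $\tau$, and let $\gamma^i$ be the geodesic from $0$ to $x+e$ in $\tau^i$. The difference $D_i:=\tau^i(\gamma^i)-\tau(\gamma)$ satisfies
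\begin{equation}\label{E:Di}
\bE D_i=\bar T(x+e)-\bar T(x).
\end{equation}

We work on the event that $\tau$ and all the $\tau^i$ lie in $\cG_n$. Its complement contributes $o(1)$ to every expectation below, since passage times have polynomially bounded second moments.

A path in one of $\tau$, $\tau^i$ is converted to a path in the other by translating its part above level $i$ and inserting one edge at each crossing of layer $i$. Let $N_i$ be the larger of the numbers of crossings of layer $i$ by $\gamma$ and by $\gamma^i$. Then $|D_i|\le3hN_i$. Converting $\gamma^i$ and erasing loops gives a self-avoiding path $\pi^i$ from $0$ to $x$ with
\begin{equation}\label{E:competitor}
\tau(\pi^i)\le\tau(\gamma)+6hN_i.
\end{equation}
Loops are erased only between the first and last visits to the levels $i$ and $i+1$.

\emph{Step 2: exceptional layers.} Let $\pi$ be the geodesic from $0$ to $x$ or to $x+e$ in a configuration of $\cG_n$. Then $|\pi|\le Cn$ and $E(\pi)\le L\lambda$.

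If $\pi$ crosses a layer more than $k$ times, the subpath from the first crossing to the last has more than $k$ edges. By Lemma~\ref{L:paths}(ii), its excess is at least $c$ times its length. If disjoint subpaths of this kind have total length $U>0$, then Lemma~\ref{L:paths}(i) at scale $1$ gives
\[
cU\le L\lambda+Ch\bigl(U/k+\sqrt{Un/k}\bigr),
\]
so $U\le Ln/k$. By the Vitali covering lemma, the union of all these subpaths has at most $Ln/k$ edges. Since each $\gamma^i$ has the law of the geodesic to $x+e$,
\begin{equation}\label{E:crossings}
\sum_i\bE[N_i;\,N_i>k]\le Ln/k.
\end{equation}

Call a subpath $\pi'$ \emph{wasteful} if $|\pi'|\ge G$ and $E(\pi')\ge y|\pi'|/(J\ell)$. If disjoint wasteful subpaths have total length $U>0$, then Lemma~\ref{L:paths}(i) at scale $\ell$ gives
\[
\frac{yU}{J\ell}\le L\lambda+Cy\Bigl(\frac UG+\sqrt{\frac{Un}{G\ell}}\Bigr).
\]
By \eqref{E:scale}, this implies $U\le L(\lambda\ell/y+n\ell/G)\le Ln/k^2$.

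Say that $i$ is \emph{calm} if $10G\le i\le x_1-10G$ and no wasteful subpath of $\gamma$ or $\gamma^i$ comes within $10G$ of level $i$. By the covering lemma again, the expected number of layers that are not calm is at most $Ln/k^2$. Near a calm layer, Lemma~\ref{L:paths}(ii) shows that neither path ever falls back by $G$ levels, and that each crosses $G$ levels in at most $CG$ steps.

\emph{Step 3: a shear usually has only a local effect.} Say that $i$ is \emph{good} if it is calm, $N_i\le k$, and there are sites $u$ and $v$ such that
\[
u\in\gamma\cap\gamma^i,\quad u_1\in[i-5G,i-2G],\qquad v\in\gamma\cap(\gamma^i-e),\quad v_1\in[i+2G,i+5G].
\]

Suppose that $i$ is calm and $N_i\le k$, but no such $u$ exists. Take a subpath of $\gamma^i$ that crosses the levels $[i-4G,i-3G]$ and stays within them. It is part of $\pi^i$, has at most $CG$ edges, and is not wasteful. By \eqref{E:irregular}, its irregular pieces cover at most $G/2$ levels. A cell spans at most $CJ\ell$ levels, so at least $cG/(J\ell)$ distinct cells contain a regular piece. These cells lie within the levels $[i-5G,i-2G]$, where $\pi^i$ avoids $\gamma$. By \eqref{E:competitor}, they are all $7hk$-tied. The same argument applies if no $v$ exists.

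A cell is counted in this way for at most $CG$ values of $i$. By Proposition~\ref{P:ties}, the expected number of these values is at most $Lnk/y\le Ln/k^2$. Combining this with Step 2 gives
\begin{equation}\label{E:bad}
\sum_i\bE[N_i;\,i\text{ is not good}]\le Ln/k.
\end{equation}

Now let $i$ be good. Up to $u$, both $\gamma$ and $\gamma^i$ stay below level $i$, where $\tau$ and $\tau^i$ agree. Each of the two initial segments is optimal and is available in the other configuration, so they have equal weights. The same holds for the final segments from $v$ and from $v+e$. Thus $D_i$ is the difference between the weights of the two middle segments, and these stay within $7G$ of level $i$.

\emph{Step 4: many shears.} Put $M:=\lfloor x_1/(20G)\rfloor$. Choose $j$ uniformly from $\{0,\dots,20G-1\}$, independently of $\tau$, and shear simultaneously at the $M$ layers $j,j+20G,j+40G,\dots$. The resulting configuration has the law of $\tau$.

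Build a path in it from $0$ to $x+Me$ out of translates of the parts of $\gamma$. At a sheared layer that is good, use the middle segment of $\gamma^i$ in place of that of $\gamma$. At any other sheared layer, insert one edge at each crossing. These modifications occupy disjoint ranges of levels. The weight of the path is therefore at most
\[
\tau(\gamma)+\sum_iD_i+6h\sum_iN_i\mathbf 1\{i\text{ is not good}\},
\]
where the sums are over the sheared layers. By \eqref{E:Di} and \eqref{E:bad},
\[
\bar T(x+Me)\le\bar T(x)+M\bigl(\bar T(x+e)-\bar T(x)\bigr)+LM/k.
\]

The same argument applies with $x+e$ and $-e$ in place of $x$ and $e$. When we add the two inequalities, the middle terms cancel. Using \eqref{E:alex} and \eqref{E:meanupper}, we get
\[
\mu(x+Me)+\mu(x-Me)\le2\mu(x)+L\lambda+LM/k.
\]
The left side is at least $p'\cdot(x+Me)+p\cdot(x-Me)$. By \eqref{E:scale}, $M\ge cn^{-2a}k^{10}$. Hence
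\[
(p'-p)\cdot e\le L\lambda/M+L/k\le Ln^{2a}\lambda^{-1/9}.
\]
This bounds all coordinates of $p'-p$ but the first. The first obeys a bound of the same form, because $(p'-p)\cdot x=g(x)\le L\lambda$ and $x_1\ge cn$. The theorem follows from the choice of $a$.
\end{proof}

\section{Averaged passage times}\label{S:average}

We now prove Theorem~\ref{T:var}. For $x\ne0$, fix a normal $p(x)$ at $x$. Let $\sigma(x)$ be the least $\sigma\ge1$ such that
\[
\bP\{|T(0,x)-\mu(x)|>\sigma\}\le\exp\bigl(-(\log|x|)^2\bigr).
\]
By \eqref{E:conc}, for every normal $p$ and every large $n\ge|x|$,
\begin{equation}\label{E:sigma}
\sigma(x)\le C(\log n)^2\bigl(g(x)+z_{p,n}(n)\bigr).
\end{equation}

We treat the two assertions of the theorem together. Constants may now depend on $\eta$, and $r_0$ is a large constant.
\begin{itemize}
\item In the \emph{unconditional case}, $\eta>0$ is arbitrary, and a site $x$ is \emph{visible} if $|x|\ge r_0$ and $\sigma(x)\ge N^\eta$.
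\item In the \emph{conditional case}, $\eta$ comes from Hypothesis~\ref{H:poly}, and every site with $|x|\ge r_0$ is \emph{visible}. These sites have $\sigma(x)\ge|x|^\eta$, because $\bE T(0,x)^4\le C|x|^4$.
\end{itemize}
Write $\gamma_p$ for the geodesic from $0$ to $\{x:p\cdot x\ge N\}$.

\begin{lemma}\label{L:drift}
Suppose that $x$ is visible and that $\cG_n$ holds for all $n\ge|x|$. If $p$ is in the support of $m$ and $x\in\gamma_p$, then $|x|\le CN$ and
\[
|p-p(x)|\le\sigma(x)^{-0.11}.
\]
\end{lemma}

\begin{proof}
Put $n_k:=2^k|x|$. Let $x^{(k)}$ be the first site of $\gamma_p$, from $x$ onwards, with norm $n_k$. Let $K$ be the last index for which this site exists, and put $p^{(k)}:=p(x^{(k)})$ for $k\le K$. Let $x^{(K+1)}$ be the endpoint of $\gamma_p$ and put $p^{(K+1)}:=p$. Write $\lambda_k$ for the value of $z_{p^{(k)},n_k}(n_k)$, and $h_k:=(\log n_k)^2$.

We have $n_{K+1}\ge cN$. Compare $\gamma_p$ with the geodesic to a site $v$ that has bounded gap and $N\le p\cdot v\le N+C$. On $\cG_{n_{K+1}}$, this shows that $\gamma_p$ has excess at most $Ch_{K+1}\lambda_{K+1}$, and hence that $n_{K+1}\le CN$.

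Thus, for every $1\le k\le K+1$, we have $E(0,x^{(k)})\le Ch_k\lambda_k$ with respect to the normal $p^{(k)}$. If $u$ is $x$ or $x^{(k-1)}$, then $E(0,u)=E(0,x^{(k)})-E(u,x^{(k)})$. So \eqref{E:conc} and \eqref{E:sigma} give
\[
g(u)\le Ch_k\lambda_k,\qquad\sigma(u)\le Ch_k^2\lambda_k.
\]
In particular, $\lambda_k\ge n_k^{\eta/2}$. This follows by taking $u=x$ in the unconditional case and $u=x^{(k-1)}$ in the conditional case.

If $p^{(k)}\in\cP$, then Theorem~\ref{T:smooth} with $\beta=0.111$ yields
\[
|p^{(k-1)}-p^{(k)}|\le\lambda_k^{-0.111}\le Ch_k\,n_k^{-\eta/2000}\,\sigma(x)^{-0.11}.
\]
The sum of the factors $Ch_kn_k^{-\eta/2000}$ is as small as we please when $r_0$ is large. Downward induction from $k=K+1$ shows that all the $p^{(k)}$ belong to $\cP$, and summing the inequalities completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:var}]
Assign to each edge one of its endpoints $x$, and partition the edges into \emph{blocks} as follows. The edges with $x$ not visible form one block $B_0$. The others are grouped according to the powers of two $r$ and $s$ with
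\[
r\le|x|<2r,\qquad s\le\sigma(x)<2s,
\]
and according to the cube that contains $p(x)$ in a grid of mesh $s^{-0.11}$.

Let a superscript $B$ indicate that the weights in the block $B$ have been resampled. The Efron--Stein inequality gives
\[
\Var Y_N\le\sum_B\bE\bigl(Y_N^B-Y_N\bigr)_+^2.
\]
If $\gamma_p$ avoids $B$, then resampling does not increase the passage time to the half-space. Otherwise it increases it by at most $T^B(0,u)-T(0,u)$, where $u$ is the far endpoint of the last edge of $\gamma_p$ in $B$.

In the conditional case $B_0$ is a fixed finite set and contributes $O(1)$. Consider $B_0$ in the unconditional case. Outside an event whose probability is smaller than every power of $N$, all the $\gamma_p$ stay within distance $CN$ of the origin and the increase is at most $N^{2\eta}$. Here we use the definition of $\sigma$ when $|u|>N^\eta$, and a bound on the weights when $|u|\le N^\eta$. Since $\bE Y_N^4\le CN^4$, the block contributes $O(N^{4\eta})$.

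Next fix $r$ and $s$. Outside an event of probability $C\exp(-c(\log r)^2)$, the events $\cG_n$ hold for all $n\ge r$, and the increase is at most $Cs(\log r)^2$ for every block with these parameters. For given $r$ there are polynomially many blocks, and their increases have moments that are polynomial in $r$. The exceptional events therefore contribute $O(1)$ in total.

Off the exceptional event, put $m_B:=m\{p:\gamma_p\text{ uses an edge of }B\}$. By Lemma~\ref{L:drift}, the normals counted by $m_B$ lie in a ball of radius $Cs^{-0.11}$, and each normal is counted for at most $C$ blocks with these parameters. Hence
\[
\sum_Bm_B^2\le Cs^{-0.11(d-1)}\le Cs^{-2.09},
\]
because $d\ge20$. These blocks therefore contribute at most $C(\log r)^4s^{-0.09}$.

In both cases $m_B>0$ implies $s\ge cr^\eta$. The sum over dyadic $r$ and $s$ is thus bounded uniformly in $N$. Since $\eta$ is arbitrary in the unconditional case, the theorem follows.
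\end{proof}

\section{The seed and the tail $\sigma$-field}\label{S:tail}

By symmetry, it suffices to construct the first coordinates of $\Phi$ and $H$. Let $\tilde p$ be $p$ with the sign of its first coordinate reversed, and put $\theta:=2\int p_1\,m(dp)$. For a finite set $A$, define
\[
F_N(A):=\frac1{\theta N}\int_N^{2N}\!\!\int\Bigl(T(A,\{x:\tilde p\cdot x\ge r\})-T(A,\{x:p\cdot x\ge r\})\Bigr)\,m(dp)\,dr
\]
and $H_N(A):=\bE F_N(A)$. By reflection symmetry, $H_N(\{0\})=0$.

Start the chain at $0$ and suppose that $N\ge Ck$. Then $X_k$ meets none of the half-spaces. By the strong Markov property, the time still needed to reach one of them is distributed as a fresh passage time from $X_k$. The time already spent cancels in the difference. Thus $H_N(X_k)$ is the conditional expectation of $F_N(\{0\})$ given the continuous time history up to the arrival of the $k$-th site. Consequently, $H_N(X_1),\dots,H_N(X_k)$ is a martingale, and
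\begin{equation}\label{E:L2}
\bE^0H_N(X_k)^2\le C\sup_{N\le r\le2N}\Var Y_r.
\end{equation}

We also need to know how $H_N$ behaves under translations. Let $A$ be connected, contain $0$, and have $k$ sites. Proposition~\ref{P:conc} gives
\[
\bE\,T(A,\{x:p\cdot x\ge r\})=r+O(k+r^{3/4}).
\]
Translating $A$ by $v$ has the same effect as replacing $r$ by $r-p\cdot v$. In the integral over $r$, this changes only the two ends of the range. Since $(p-\tilde p)\cdot v=2p_1v_1$, we obtain, for $|v|\le cN$,
\begin{equation}\label{E:equivariant}
H_N(A+v)=H_N(A)+v_1+O\bigl(|v|(k+N^{3/4})/N\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:seed}]
For a connected set $A$ with $k$ sites, let $v$ be its lexicographically least site and put
\[
\Phi_1(A):=v_1+H_{k^4}(A-v).
\]
Translating $A$ by $x$ adds $x_1$ to this quantity, so we may take the seed to be $0$. Then $|v|\le k$ for $A=X_k$, and \eqref{E:equivariant} gives $\Phi_1(X_k)=H_{k^4}(X_k)+O(1)$. Now apply \eqref{E:L2} and Theorem~\ref{T:var}.
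\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tail}]
For each finite connected $A$ the sequence $H_N(A)$ is bounded, since $|T(A,\cdot)-T(0,\cdot)|\le\max_{v\in A}T(0,v)$. Choose a subsequence along which $H_N$ converges pointwise, and take the limit as the first coordinate of $H$.

By \eqref{E:equivariant}, $H(A+x)=H(A)+x$. The martingale property passes to the limit, because each state has finitely many successors. Hence $H$ is harmonic. By \eqref{E:L2}, Theorem~\ref{T:var} and Fatou's lemma, $H(X_k)$ is bounded in $L^2$. It therefore converges almost surely and in $L^2$ to a tail measurable random vector.

If this limit were constant under $\bP^0$, then $H$ would vanish on every connected set that contains $0$. That is impossible, because
\[
H(\{0,e_1\})=H(\{-e_1,0\})+e_1.\qedhere
\]
\end{proof}

\end{document}
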